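\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmagain}{Theorem 1}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}

\title{Breaking the $\log n$ Barrier on Deterministic Parallel Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been known since 1982 that a deterministic CRCW PRAM with a linear number of processors can find the connected components of a graph in $O(\log n)$ time. Randomized algorithms beat this bound when the components have small diameter $d$, and it has been open whether deterministic ones can. We present a deterministic algorithm that runs in $O(\log d+(\log\log n)^2)$ time on $m+n$ processors. This is $o(\log n)$ for every $d=n^{o(1)}$. The algorithm alternates between pointer jumping and the choice of a sparse set of leaders. It performs $O((m+n)(\log\log n)^2)$ work and uses $O((m+n)n^{\epsilon})$ memory. Within the same bounds it finds a rooted spanning forest, for which the best published PRAM algorithm is randomized and takes $O(\log d\cdot\log\log_{m/n}n)$ time.
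\end{abstract}

\section{Introduction}

In the \emph{connectivity} problem we are given an undirected graph with $n$ vertices and $m$ edges. We must label the vertices so that two of them have the same label exactly when a path joins them. Often a \emph{rooted spanning forest} is required as well. Both tasks are solved sequentially by one graph search, and both are the first step of many parallel graph algorithms.

The classical parallel time bound is $O(\log n)$. Shiloach and Vishkin~\cite{SV} achieved it deterministically with $O(m+n)$ processors on a PRAM with concurrent reads and writes (CRCW). One may hope for more when every component has diameter at most $d$ and $d$ is small, but the two obvious methods do not go far. Squaring the adjacency matrix takes $O(\log d)$ time and far too many processors. Spreading labels along the edges takes few processors, but needs about $d$ steps. On a union of bounded-degree expanders, for example, $d=\Theta(\log n)$ and nothing is gained.

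Liu, Tarjan and Zhong~\cite{LTZ}, building on~\cite{ASSWZ,BDELM}, overcame this with a randomized algorithm that runs in $O(\log d+\log\log_{m/n}n)$ time on $O(m+n)$ processors. Farhadi, Liu and Shi~\cite[Section~1.2]{FLS} then asked whether connectivity can be computed \emph{deterministically} in sublogarithmic time with $O(m+n)$ processors. They noted that no answer was known, even if the total work is allowed to be suboptimal.

\subsection{Our contribution}

We answer this question positively.

\begin{theorem}\label{thm:main}
For every constant $\epsilon>0$ there is a deterministic ARBITRARY CRCW PRAM algorithm that computes the connected components and a rooted spanning forest of any graph in
\[
O\bigl(\log d+(\log\log n)^2\bigr)
\]
time. It uses $m+n$ processors, $O((m+n)(\log\log n)^2)$ work and $O((m+n)n^\epsilon)$ memory cells, and it does not need to know $d$.
\end{theorem}

The running time is sublogarithmic whenever $d=n^{o(1)}$, which is the same range as for the randomized algorithm of~\cite{LTZ}. For polylogarithmic diameter the deterministic bound drops from $O(\log n)$ to $O((\log\log n)^2)$. For spanning forests, the randomized bound of~\cite{LTZ} is $O(\log d\cdot\log\log_{m/n}n)$. Theorem~\ref{thm:main} improves on it for sparse graphs as soon as $\log d=\omega(\log\log n)$.

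Our algorithm resembles the one with which Avin and Els\"asser~\cite{AE} broke the $\log n$ barrier for rumor spreading. They declare a sparse set of nodes to be \emph{leaders} and let the other nodes, the \emph{connectors}, reach leaders by pointer jumping. They then balance the time spent on building this structure against the time spent on using it. We build a similar structure repeatedly and without coins. Choosing leaders deterministically is slow: it requires a global count, which takes $\Theta(\log\log n)$ time. We therefore balance each choice of leaders with $h\ge\log\log n$ steps of pointer jumping. In such a round every vertex either learns all vertices of its own level within distance $2^h$, or ends up in a vertex of a higher level. There are $O(\log\log n)$ levels, and we show that a suitably weighted length of every path shrinks by a factor $2^{\Omega(h)}$ per round. Hence the cost of counting multiplies the number of levels, but not $\log d$.

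Two more ingredients are needed. The first is a deterministic way to list the neighbors of a vertex, or to exhibit many of them, with one processor per edge. The second is a backward pass that turns the whole computation into a spanning forest at no extra asymptotic cost.

\section{Preliminaries - Parallel Connectivity}\label{sec:prelim}

The input is a simple graph on the vertices $0,\dots,n-1$, given as an array of edges. We let $d$ be the largest diameter of a component, or $2$ if that is larger. Logarithms are binary. We write
\[
N=m+n,\qquad \tau=\lceil\log\log n\rceil,\qquad \Lambda=2^\tau .
\]
Thus $N\le n^2$ and $\log n\le\Lambda<2\log n$, and vertex names have $\Lambda$ bits. We assume that $n$ exceeds a sufficiently large constant.

In an ARBITRARY CRCW PRAM, synchronous processors share a memory whose cells are initially zero. Words and addresses have $O(\log n)$ bits, and the usual arithmetic and bitwise operations take constant time. If several processors write to one cell, an arbitrary one succeeds. Our bounds hold however these conflicts are resolved. The \emph{work} is the total number of operations of non-idle processors. Processors that hold the same $O(\log n)$-bit key can \emph{elect} one of themselves in constant time: each writes its index to the cell addressed by the key and reads that cell back.

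We use the address space freely. This is justified by a standard simulation, which runs any algorithm with $p$ processors and time $t$ in $O(ptn^{\epsilon/2})$ cells with constant slowdown. It keeps the accessed cells in a trie of constant depth and degree at most $n^{\epsilon/2}$, and reserves $O(1)$ fresh trie nodes for each processor and step. A processor that meets a null pointer tries to install one of its own nodes, and follows whichever write succeeded.

The algorithm maintains a multigraph, the \emph{current graph}. Each edge is stored as two opposite arcs, each with a tail and a head. Loops are ignored, and a vertex without other edges is \emph{isolated}. The current graph changes by two operations only.
\begin{itemize}
\item A \emph{contraction of depth $H$} takes a rooted forest of depth at most $H$ that consists of current edges and contains all vertices. It replaces every vertex $x$ by its root $\rho(x)$. The roots are found in $O(\log(H+1))$ time by \emph{pointer jumping}, that is, by repeatedly replacing each pointer by the pointer of its target.
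\item In a \emph{shortcut}, each vertex $v$ holds a set $D(v)$ of vertices equal or adjacent to $v$. Some edges are added, each of which has both ends in a common set $D(v)$.
\end{itemize}
Both operations preserve the components, and neither increases a distance. We use three known results.

\begin{fact}[Goldberg and Zwick~\cite{GZ}]\label{f:gz}
Given bits $a_1,\dots,a_k$, one can compute deterministically, in $O(\log\log k)$ time and $O(k)$ work, integers $0=s_0,s_1,\dots,s_k$ with $s_i-s_{i-1}\ge a_i$ and $s_k\le2\sum_i a_i$.
\end{fact}

So if $r$ cells of an array are marked, we can \emph{estimate} $r$ by a number in $[r,2r]$. We can also \emph{compress} the marked cells into an array of length at most $2r$, by moving cell $i$ to position $s_i$.

\begin{fact}[\cite{CV86,GPS}]\label{f:cv}
Suppose that items have distinct $O(\log n)$-bit names, and that each item $v$ points to an item $f(v)\ne v$. With one processor per item, one can compute deterministically in $O(\log^*n)$ time a coloring with $O(1)$ colors in which $v$ and $f(v)$ always differ.
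\end{fact}

\begin{fact}[\cite{Nair} and the prime number theorem]\label{f:primes}
For every sufficiently large integer $Q$ we have $\operatorname{lcm}(1,\dots,Q)\ge2^Q$, and the interval $(Q,2Q]$ contains at least $Q/(3\log Q)$ primes.
\end{fact}

\section{Related Work}

Much of the work after~\cite{SV} kept the time at $O(\log n)$ and reduced the number of operations. Cole and Vishkin~\cite{CV91} obtained $O((m+n)\alpha(m,n))$ work deterministically, and Gazit~\cite{Gazit} obtained linear work with randomization. Some restriction such as small diameter is needed for much faster algorithms, since general graphs require $\Omega(\log n/\log\log n)$ time with polynomially many processors~\cite{BH}.

Algorithms with linear resources and time close to $\log d$ first appeared in the massively parallel computation (MPC) model. Andoni et al.~\cite{ASSWZ} alternated neighborhood doubling with contraction to random leaders, and obtained $O(\log d\cdot\log\log_{m/n}n)$ rounds for components and spanning forests. Behnezhad et al.~\cite{BDELM} gave the vertices individual levels and budgets, and obtained $O(\log d+\log\log_{m/n}n)$ rounds for components. Liu et al.~\cite{LTZ} carried both results to the PRAM by random hashing. We take the levels and budgets from these papers, and our Lemma~\ref{l:walk} is a long-range version of their path argument. Farhadi et al.~\cite{FLS} gave a randomized algorithm with linear work and $O(\log(1/\lambda)+\log\log n)$ time, where $\lambda$ is the least spectral gap of a component.

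The closest deterministic results are those of Coy and Czumaj~\cite{CC} and of Fischer, Giliberti and Grunau~\cite{FGG}. They match the bound of~\cite{BDELM} in the MPC model by choosing the leaders from a small sample space, a method that goes back to Luby~\cite{Luby} and that we use as well. Their algorithms sort and compute exact sums in a constant number of rounds. On a PRAM each such step takes $\Omega(\log n/\log\log n)$ time~\cite{BH}, so they do not yield Theorem~\ref{thm:main}.

Our subroutines adapt several classical devices: hashing a small set by trying all small moduli~\cite{FKS,Ragde}, naming strings by doubling their length~\cite{KMR}, and linking integers by halving their length~\cite{BDHPRS}. In the setting of rumor spreading, Haeupler and Malkhi~\cite{HM} improved the bound of~\cite{AE} to $O(\log\log n)$ by letting clusters grow doubly exponentially. Both of those algorithms are randomized and work on the complete graph.

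\section{Deterministic Connectivity in $O(\log d+(\log\log n)^2)$-time}

We describe the algorithm in Section~\ref{sec:algo}. Section~\ref{sec:analysis} supplies its subroutines and proves Theorem~\ref{thm:main}.

\subsection{Algorithm - Leaders and Connectors without Coins}\label{sec:algo}

During the main phase every non-isolated vertex $v$ has a \emph{level} $\ell(v)$. Level $\ell$ has a budget $b_\ell$ and will never hold more than $n_\ell$ vertices, where
\[
k_0=80\tau,\qquad k_{\ell+1}=k_\ell+\lfloor k_\ell/80\rfloor,\qquad b_\ell=4^{k_\ell},\qquad n_\ell=N/b_\ell^{20}.
\]
We have not tried to optimize the constants. The definitions give
\begin{equation}\label{eq:par}
b_0=\Lambda^{160},\qquad b_{\ell+1}\ge4b_\ell,\qquad n_{\ell+1}\ge\frac{n_\ell}{b_\ell^{1/4}}\ge\frac{8\Lambda n_\ell}{\sqrt{b_\ell}} .
\end{equation}
Let $L=160\tau$. Since $k_{\ell+1}\ge(1+1/160)k_\ell$, we have $k_L\ge k_0\Lambda$, and hence $n_L<1$. Only the levels with $n_\ell\ge1$ are ever used. Their parameters fit into a word and are computed in $O(\tau)$ time.

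A vertex with budget $b$ uses two kinds of arrays, both of which may have empty cells. A \emph{table} of a set $S$ has $b^3$ cells and contains exactly the elements of $S$. A \emph{witness} for $S$ has $b^6$ cells, contains only elements of $S$, and contains more than $b$ distinct ones.

The algorithm has four phases.

\begin{itemize}
\item[] \textbf{Phase 0} - Apply the contraction of Lemma~\ref{l:merge} $20\log b_0$ times. Compress the vertices that are still non-isolated into an array, and give them level $0$.
\item[] \textbf{Phase 1} - Partition the arcs into \emph{chunks}, each consisting of at most $\Lambda^2$ arcs with a common tail (Lemma~\ref{l:chunks}). Every arc added later forms a chunk by itself.
\item[] \textbf{Phase 2} - For $h=\tau,2\tau,4\tau,\dots$, as long as $h\le\Lambda$, run a \emph{sub-phase}. It consists of $4L$ rounds with parameter $h$, followed by a test. The phase ends as soon as a test succeeds.
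\item[] \textbf{Phase 3} - Undo all contractions and shortcuts in reverse order, producing the labels and the forest (Lemma~\ref{l:undo}).
\end{itemize}

We now specify a round. Let $V_\ell$ be the set of non-isolated vertices of level $\ell$ at its start, and let $G_\ell$ be the subgraph that they induce at that time. For $v\in V_\ell$, let $B_i(v)$ be the set of vertices within distance $2^i$ of $v$ in $G_\ell$. A round has three parts.

\paragraph{Jumping.} This part has steps $0,1,\dots,h$. In any step a vertex may \emph{stop}, in which case it executes no later step. It \emph{survives} step $i$ if it does not stop in steps $0,\dots,i$.

In step $0$, a vertex with a neighbor of a higher level stops and is called \emph{attracted}. Every other vertex $v$ obtains a table of $B_0(v)$ or a witness for it (Lemma~\ref{l:nbrs}). A table is kept as $T_0(v)$. A vertex that obtains a witness stops and is called \emph{saturated}.

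In step $i\ge1$, each survivor $v$ of step $i-1$ inspects $T_{i-1}(v)$. If this table contains a vertex that stopped in an earlier step, then $v$ stops and is called \emph{blocked}. Otherwise $v$ adds edges from itself to all members of
\[
U=\bigcup_{u\in T_{i-1}(v)}T_{i-1}(u)
\]
and obtains a table of $U$ or a witness for it (Lemma~\ref{l:pack}). A table is kept as $T_i(v)$. With a witness, $v$ stops and is again called saturated.

\paragraph{Leaders.} In each $V_\ell$ we choose a small set of \emph{leaders} such that every saturated vertex is a leader or has a leader in its witness (Lemma~\ref{l:leaders}).

\paragraph{Connectors.} A vertex that has stopped and is not a leader is a \emph{connector}. An attracted connector points to a neighbor of a higher level. A blocked connector points to a vertex of its last table that stopped earlier. A saturated connector points to a leader in its witness. These pointers form a forest (Lemma~\ref{l:round}), which we contract by pointer jumping. Finally, every leader increases its level by one.

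\medskip
In the test that ends a sub-phase, a vertex is a \emph{center} if it has no neighbor with a smaller name. Every other vertex tries to point to an adjacent center. The test succeeds if all of them can do so and no edge joins two of the resulting stars. In that case we contract the stars, which leaves only isolated vertices. Otherwise nothing is changed. The test takes constant time, and it succeeds if every component is a clique.

\subsection{Analysis of the Algorithm}\label{sec:analysis}

The analysis proceeds as follows. Lemmas~\ref{l:merge} and~\ref{l:chunks} implement Phases 0 and 1, after which a polylogarithmic number of processors is available for every vertex and $\Lambda$ processors for every chunk. Lemmas~\ref{l:pack} and~\ref{l:nbrs} use these processors to build tables and witnesses. Lemma~\ref{l:leaders} chooses the leaders, and Lemma~\ref{l:round} concludes that a round takes $O(h)$ time and that no level overflows. Lemma~\ref{l:walk} measures the progress made in a round. Lemma~\ref{l:undo} implements Phase 3, and the main theorem then adds up the costs.

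\begin{lemma}\label{l:merge}
In a multigraph with $O(N)$ vertices and edges, one can find in $O(\log^*n)$ time with $O(N)$ processors a contraction of depth $2$ that merges every non-isolated vertex with at least one other vertex. If every vertex has at most two neighbors, then each contracted tree has at most four vertices.
\end{lemma}
\begin{proof}
Each non-isolated vertex $v$ picks a neighbor $f(v)$ by a concurrent write, and we apply Fact~\ref{f:cv}. For each color in turn, every unmatched $v$ of that color proposes to $f(v)$ if $f(v)$ is unmatched. Each vertex that receives proposals is matched to one of the proposers. No vertex proposes and receives in the same turn, so the result is a matching. If $v$ remains unmatched, then $f(v)$ is matched. Root each matching edge at one of its ends, and make every unmatched $v$ a child of $f(v)$. If every vertex has at most two neighbors, then each end of a matching edge gains at most one such child.
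\end{proof}

After $j$ applications, every non-isolated vertex stands for at least $2^j$ original vertices. Hence Phase 0 leaves at most $n/b_0^{20}\le n_0$ non-isolated vertices. It takes $O(\tau\log^*n)$ time.

\begin{lemma}\label{l:chunks}
Phase 1 can be performed in $O(\tau\log^*n)$ time with $O(N)$ processors, so that the chunks have distinct numbers in a range of size $O(N/\Lambda)$.
\end{lemma}
\begin{proof}
We first link the non-loop arcs of each tail into a cyclic list. Suppose, more generally, that items are divided into groups, and that the items of a group carry distinct tags of $K$ bits, where $K$ is a power of two. Initially the groups are given by the tails, the tag of an arc is its position in the arc array, and $K=2\Lambda$.

If $K=1$, a group has at most two items and is linked directly. Otherwise we elect, within each group, one item for every value taken by the first half of the tags. The elected items of a group form a new group, tagged by their first halves. For each elected item $r$, the items that lost against $r$ form a new group, tagged by their second halves. Every item lies in exactly one new group, and each new group is named after an elected member. We link all new groups recursively, in parallel. Then each $r$ that has losers picks one of them, $z$, and exchanges the successors of $r$ and $z$. This splices the cycle of $z$ into the cycle of $r$. Different exchanges involve different items, so they can be made simultaneously. The recursion has depth $O(\tau)$ and takes constant time per level.

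Now regard the cyclic lists as a graph whose vertices are the arcs, and apply Lemma~\ref{l:merge} to it $\tau$ times. Throughout, every vertex has at most two neighbors. The resulting vertices are the chunks. Each has at most $4^\tau=\Lambda^2$ arcs, and each is a whole list or has at least $2^\tau=\Lambda$ arcs. So there are at most $2m/\Lambda+n_0=O(N/\Lambda)$ chunks, and we number them by Fact~\ref{f:gz}.
\end{proof}

The arcs of a chunk keep a common tail under all later contractions.

We turn to Phase 2. It has at most $\tau$ sub-phases, and therefore at most $4L\tau=640\tau^2\le\Lambda$ rounds. We call a round \emph{regular} if $|V_\ell|\le n_\ell$ for all $\ell$. Lemma~\ref{l:round} will show that every round is regular.

\begin{observation}\label{o:alloc}
In a regular round, every $v\in V_\ell$ can be given $b_\ell^{19}$ processors of its own in $O(\tau)$ time and $O(N)$ work. In $O(h)$ time all these processors together perform $O(N)$ work. The arcs added in all regular rounds fit into $N/\Lambda$ cells reserved in advance.
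\end{observation}
\begin{proof}
For all levels at once, compress $V_\ell$ from the array built in Phase 0 into at most $2n_\ell$ slots. This takes $O(Ln_0)$ work. Each slot owns a fixed block of $b_\ell^{19}$ processors. By~\eqref{eq:par} there are at most $2N\sum_\ell1/b_\ell\le3N/b_0$ such processors, and $h\le\Lambda\le b_0$. In one jumping step a slot adds at most $2b_\ell^6$ arcs, so the step needs at most $\sum_\ell4n_\ell b_\ell^6\le N/b_0$ cells. At most $\Lambda^2$ steps add arcs, and $N\Lambda^2/b_0\le N/\Lambda$.
\end{proof}

In particular, there are always $O(N)$ arcs and $O(N/\Lambda)$ chunks.

\begin{lemma}\label{l:pack}
Let $b\ge\Lambda$, and let $S$ be the set of $\Lambda$-bit integers occurring in a given array of $b^6$ cells. In constant time, $b^9$ processors can do one of the following: find $q\le b^3$ such that $x\mapsto x\bmod q$ is injective on $S$, together with a table of $S$, or report correctly that $|S|>b$. In the second case the given array is a witness for $S$.
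\end{lemma}
\begin{proof}
For each $q\le b^3$, write every entry $x$ to cell $x\bmod q$ of an empty array belonging to $q$, and read the cell back. Reject $q$ if some entry reads a value different from itself. If some $q$ is not rejected, choose one. Its array is a table of $S$.

It remains to show that some $q$ is not rejected when $|S|\le b$. The product of the positive differences of elements of $S$ is then at most $2^{\Lambda b^2/2}\le2^{b^3/2}$. By Fact~\ref{f:primes} this is less than $\operatorname{lcm}(1,\dots,b^3)$. So some $q\le b^3$ does not divide the product, and hence divides none of the differences.
\end{proof}

This lemma implements the jumping steps $i\ge1$, because $U$ is listed by $b^3$ tables of $b^3$ cells each. Step $0$ is harder. The arcs of a vertex are scattered, they may be very numerous, and each has only one processor.

\begin{lemma}\label{l:nbrs}
In a regular round, all non-isolated vertices $v$ can obtain a table of $B_0(v)$ or a witness for it in $O(\tau)$ time and $O(N)$ work.
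\end{lemma}
\begin{proof}
We first describe a procedure \textsc{Collect}. Its input is an array of $O(N/\Lambda)$ cells, each of which is empty or holds a pair of non-isolated vertices $(v,x)$. Let $S(v)$ be the set of all $x$ paired with $v$. The procedure gives each $v$ a table of $S(v)$ or a witness for it. Each pair has $\Lambda$ processors.

Fix $v$, and let $b$ be its budget. For a dyadic interval $I$ of the $\Lambda$ bit positions, let $x_I$ be the integer formed by the bits of $x$ in $I$. In order of increasing length of $I$, we compute moduli $q_I\le b^3$ that are injective on $\{x_I:x\in S(v)\}$. For a single position we take $q_I=2$. If $I$ has halves $J$ and $K$, then every pair $(v,x)$ writes $x$ to the cell
\[
(x_J\bmod q_J,\ x_K\bmod q_K)
\]
of an empty $b^3\times b^3$ array belonging to $(v,I)$. Two elements go to the same cell exactly when they agree on $I$. So the array holds one element of $S(v)$ for each occurring value of $x_I$. We apply Lemma~\ref{l:pack} to these values. If it reports more than $b$ values, then the array is a witness for $S(v)$ and $v$ is finished. Otherwise we obtain $q_I$. When $I$ contains all positions, we obtain a table of $S(v)$. Intervals of equal length are treated in parallel, which needs at most $\Lambda b^9$ of the processors of $v$. There are $\tau$ lengths to treat and fewer than $2\Lambda$ intervals. Thus \textsc{Collect} takes $O(\tau)$ time and $O(N)$ work.

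Now consider the non-loop arcs whose ends have the same level. Elect one of them for each pair of tail and head. Every chunk that contains an elected arc \emph{offers} one such arc, and we run \textsc{Collect} on the offers. A vertex $v$ that receives a witness is finished, because the offered heads lie in $B_0(v)$.

Suppose instead that $v\in V_\ell$ receives a table. Different chunks of $v$ offered different heads, so at most $b_\ell^3$ chunks of $v$ contain elected arcs. Hence $v$ has at most $b_\ell^3\Lambda^2$ elected arcs. Take all elected arcs of all such vertices $v$, together with the pairs $(v,v)$. Their number is at most
\[
\sum_\ell n_\ell\,(b_\ell^3\Lambda^2+1)\le N/\Lambda .
\]
We compress them by Fact~\ref{f:gz} and run \textsc{Collect} again. This time $S(v)=B_0(v)$.
\end{proof}

\begin{lemma}\label{l:leaders}
In a regular round, the leaders can be chosen in $O(\tau)$ time and $O(N)$ work so that each $V_\ell$ contains at most $8n_\ell/\sqrt{b_\ell}$ of them.
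\end{lemma}
\begin{proof}
The levels are treated in parallel. Fix $\ell$, and put $b=b_\ell$ and $Q=b^4$. A \emph{seed} is a triple $\sigma=(q,\alpha,\beta)$, where $q\in(Q,2Q]$ is prime and $0\le\alpha,\beta<q$. It \emph{samples} a vertex $x\in V_\ell$ if $(\alpha x+\beta)\bmod q<q/\sqrt b$. Let $A_\sigma$ consist of the sampled vertices and of the saturated vertices of $V_\ell$ whose witness contains no sampled vertex. Every $A_\sigma$ is a valid set of leaders. We show by averaging that one of these sets is small.

Choose $q$ uniformly among the primes in $(Q,2Q]$, and then $\alpha$ and $\beta$ uniformly and independently. Given $q$, every vertex is sampled with the same probability $p\in[1/\sqrt b,2/\sqrt b]$. Let $v$ be saturated, and fix a set $W$ of $b$ distinct vertices in its witness. The product of their positive differences is at most $2^{b^3/2}$, so it has at most $b^3/(2\log Q)$ prime factors larger than $Q$. By Fact~\ref{f:primes}, $q$ is one of them with probability at most $3/(2b)$. For any other $q$, the elements of $W$ are distinct modulo $q$ and are therefore sampled pairwise independently. By Chebyshev's inequality, the probability that none of them is sampled is then at most $1/(pb)\le1/\sqrt b$. Consequently,
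\[
\mathbb E|A_\sigma|\le|V_\ell|\left(\frac2{\sqrt b}+\frac1{\sqrt b}+\frac3{2b}\right)\le\frac{4n_\ell}{\sqrt b}.
\]

The algorithm tries all seeds. The primes are found in constant time by trial division. There are at most $4b^{12}$ triples to consider and a witness has $b^6$ cells, so the $b^{19}$ processors of $v$ decide in constant time, for all $\sigma$, whether $v\in A_\sigma$. For all seeds in parallel we estimate $|A_\sigma|$ by applying Fact~\ref{f:gz} to the slots of level $\ell$. Some estimate is at most $8n_\ell/\sqrt b$. We elect a seed with such an estimate. Estimates are upper bounds, so the claim follows.
\end{proof}

\begin{lemma}\label{l:round}
Every round is regular and takes $O(h)$ time and $O(N)$ work. No vertex ever reaches level $L$. Moreover, the following hold in every round.
\begin{enumerate}
\item[(a)] If $v$ survives step $i$, then $T_i(v)$ is a table of $B_i(v)$, and after that step $v$ is equal or adjacent to every member of $B_i(v)$. Each step $i\ge1$ is a shortcut in which every set $D(v)$ is empty or given by a table.
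\item[(b)] The pointers of the connectors follow current edges and form a forest of depth at most $L(h+2)$.
\item[(c)] For $x\in V_\ell$, the level of $\rho(x)$ after the round is at least $\ell$. If $x$ has stopped, it is at least $\ell+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider first a regular round. The first sentence of (a) follows by induction on $i$, since $B_i(v)=\bigcup_{u\in B_{i-1}(v)}B_{i-1}(u)$. For the second, let $D(u)=B_{i-1}(u)$ if $u$ survived step $i-1$, and let $D(u)=\emptyset$ otherwise. If $v$ adds the edge $\{v,w\}$ in step $i$, then some survivor $u\in B_{i-1}(v)$ of step $i-1$ has $w\in D(u)$. Distances are symmetric, so $v\in D(u)$ as well.

The pointers follow current edges, because a vertex is equal or adjacent to all members of its tables and of its witness. Along a chain of pointers the level never decreases. A blocked connector points to a vertex of its level that stopped strictly earlier. A saturated connector points to a leader, where the chain ends. An attracted connector points to a higher level. So a chain has no cycle and contains at most $h+2$ vertices of each level. In a regular round all levels are below $L$, which gives (b).

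The first part of (c) is now clear. Let $x$ be a vertex that has stopped. If its chain contains an attracted connector, then $\rho(x)$ already had a higher level. Otherwise every vertex of the chain has stopped or is a leader. The last one is not a connector, so it is a leader, and its level increases. This proves (c).

By Observation~\ref{o:alloc} and Lemmas~\ref{l:nbrs} and~\ref{l:leaders}, the allocation of processors, step $0$ and the choice of leaders take $O(\tau)$ time. Each further jumping step takes constant time by Lemma~\ref{l:pack}. Finding the roots takes $O(\log(L(h+2)))$ time, after which every arc renames its ends in constant time. Since $h\ge\tau$, the total is $O(h)$. The steps $i\ge1$ and the search for the roots use only the processors of Observation~\ref{o:alloc}, so the work is $O(N)$.

Finally we prove regularity by induction. At most $n_0$ vertices ever have level $0$. Suppose that all rounds so far were regular. A vertex of level $\ell+1$ was a leader of level $\ell$ in one of these at most $\Lambda$ rounds. By Lemma~\ref{l:leaders} and~\eqref{eq:par}, there are at most $8\Lambda n_\ell/\sqrt{b_\ell}\le n_{\ell+1}$ such vertices. So the next round is regular too. Since $n_L<1$, level $L$ stays empty.
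\end{proof}

We now measure progress. A \emph{walk} is a sequence $X=(x_0,\dots,x_k)$ of non-isolated vertices in which consecutive vertices are equal or adjacent. In the sub-phase with parameter $h$, put $R=2^{h-1}$ and define the \emph{weight} of $X$ as
\[
\Phi(X)=\sum_{j=0}^kR^{-\ell(x_j)} .
\]
With this choice, raising a vertex by one level gains the same factor as replacing $R$ vertices of one level by a single one.

\begin{lemma}\label{l:walk}
Let $X=(x_0,\dots,x_k)$ be a walk at the start of a round. After the round, $\rho(x_0)$ and $\rho(x_k)$ are equal, or adjacent, or joined by a walk of weight at most $8\Phi(X)/R$.
\end{lemma}
\begin{proof}
Assume that $\rho(x_0)$ and $\rho(x_k)$ are neither equal nor adjacent. Call a vertex \emph{quiet} if it survives step $h$. Split $X$ into maximal \emph{runs} of consecutive positions with the same level.

In each run we select positions from left to right, starting with the first and ending with the last. From a selected position $j$ we move to $j+1$ if $x_j$ is not quiet. If $x_j$ is quiet, we move to $j+R$ or to the last position of the run, whichever comes first. By Lemma~\ref{l:round}(a), consecutive selected vertices are equal or adjacent after the jumping steps. Their images under $\rho$ therefore form a walk $X'$ from $\rho(x_0)$ to $\rho(x_k)$.

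Consider a run with $r$ positions and level $\ell$. Its weight in $X$ is $rR^{-\ell}$. By Lemma~\ref{l:round}(c), its selected vertices that are not quiet contribute at most $rR^{-\ell-1}$ to $\Phi(X')$ in total, and each selected quiet vertex contributes at most $R^{-\ell}$. From all but at most two of the selected quiet positions we move exactly $R$ places. So there are at most $\lfloor r/R\rfloor+2$ such positions. If $r\ge R$, or if the run has no quiet vertex, the run thus contributes at most $4rR^{-\ell-1}$.

It remains to treat a run with $r<R$ that contains a quiet vertex $x$. It contributes at most $rR^{-\ell-1}+2R^{-\ell}$. All its vertices lie in $B_{h-1}(x)$. Since $x$ was not blocked in step $h$, they all survived step $h-1$. The run cannot be all of $X$, because then $x_k\in B_{h-1}(x_0)$, and Lemma~\ref{l:round}(a) would contradict our assumption. So some position of $X$ is next to the run. The vertex in that position has a level different from $\ell$, and its level is not higher, because no vertex of the run is attracted. Its weight in $X$ is therefore at least $R^{-\ell+1}$. We charge the term $2R^{-\ell}$ to this position. The charge is at most $2/R$ times its weight.

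Every position is charged by at most two runs. Altogether, $\Phi(X')\le(4/R+2\cdot2/R)\,\Phi(X)$.
\end{proof}

\begin{corollary}\label{c:done}
If $(h-1)L\ge\log(d+1)$, then the test at the end of the sub-phase with parameter $h$ succeeds.
\end{corollary}
\begin{proof}
Take two distinct vertices of one component at the start of the sub-phase. Distances never increase, so they are joined by a walk of weight at most $d+1\le R^L$. Once their images are equal or adjacent, they remain so. Suppose that this does not happen within $4L$ rounds. Since $R\ge64$, we have $8/R\le R^{-1/2}$, and Lemma~\ref{l:walk} gives a walk of weight at most $R^L\cdot R^{-2L}=R^{-L}$. This is impossible, because all levels are below $L$. Hence every component is a clique when the test is made.
\end{proof}

It remains to recover a forest that consists of input edges. A \emph{height function} of a graph assigns nonnegative integers to the vertices so that, in each component, all vertices but one have a neighbor of smaller height. A vertex of least height in its component never has such a neighbor. So it suffices to check that each component has at most one exception.

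\begin{lemma}\label{l:undo}
Let $G'$ arise from $G$ by one operation of the algorithm, and let $\varphi$ be a height function of $G'$ with values less than $M$.
\begin{enumerate}
\item[(a)] For a shortcut, a height function of $G$ with values less than $2M$ can be computed in constant time by the processors of Observation~\ref{o:alloc}.
\item[(b)] For a contraction of depth $H$, a height function of $G$ with values less than $(2H+2)M$ can be computed in $O(\log(H+1))$ time. This takes constant work per arc and $O(\log(H+1))$ work per non-isolated vertex of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Isolated vertices of $G$ keep their heights. We define the new height $\psi$ on the other vertices.

(a) Let
\[
\psi(v)=\min\bigl(\{2\varphi(v)\}\cup\{2\varphi(w)+1:w\in D(v)\}\bigr).
\]
The minimum over a table is found in constant time by comparing all pairs of cells. Let $x$ have a neighbor $y$ in $G'$ with $\varphi(y)<\varphi(x)$. We show that $x$ has a neighbor in $G$ with smaller $\psi$.

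If $\psi(x)<2\varphi(x)$, then $\psi(x)=2\varphi(w)+1>\psi(w)$ for some $w\in D(x)$, and $w$ is such a neighbor. So let $\psi(x)=2\varphi(x)$. If $\{x,y\}$ is an edge of $G$, then $\psi(y)\le2\varphi(y)<\psi(x)$. Otherwise $x,y\in D(v)$ for some $v$, and $\psi(v)\le2\varphi(y)+1<\psi(x)$. In particular $v\ne x$, so $v$ is a neighbor of $x$ in $G$.

(b) In each contracted tree, elect an \emph{exit}: a vertex $y$ with a neighbor $z$ in $G$ such that $\varphi(\rho(z))<\varphi(\rho(y))$. Exactly one tree in each component has no such vertex, and there the root serves as the exit.

We mark each exit and all its ancestors. To do so, use pointer jumping to compute the depth $\delta(x)$ of each vertex and its $2^i$-th ancestor $p_i(x)$, where a root is its own parent. Mark the exits, and then, for $i=0,\dots,\lfloor\log H\rfloor$, let every marked $x$ mark $p_i(x)$. Now put
\[
\psi(x)=(2H+2)\,\varphi(\rho(x))+
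\begin{cases}
H-\delta(x)&\text{if $x$ is marked,}\\
H+1+\delta(x)&\text{otherwise.}
\end{cases}
\]
An unmarked vertex is not a root, and its parent has smaller $\psi$. A marked vertex other than the exit has a marked child, which has smaller $\psi$. An elected exit $y$ has $\psi(z)<\psi(y)$, because the second summand always lies between $0$ and $2H+1$. This leaves one exception in each component.
\end{proof}

We can now prove the main result.

\begin{thmagain}[restated]
The algorithm computes the connected components and a rooted spanning forest in $O(\log d+(\log\log n)^2)$ time, with $m+n$ processors, $O((m+n)(\log\log n)^2)$ work and $O((m+n)n^\epsilon)$ memory cells.
\end{thmagain}
\begin{proof}
Phases 0 and 1 take $O(\tau\log^*n)=O(\tau^2)$ time with $O(N)$ processors.

In Phase 2, the largest admissible parameter exceeds $\Lambda/2$. It satisfies the condition of Corollary~\ref{c:done}, because $\log(d+1)\le\Lambda$. So some test succeeds. Let $h$ be the parameter of the last sub-phase that is run. Either $h=\tau$, or the previous test failed and hence $(h/2-1)L<\log(d+1)$. In both cases $Lh=O(\tau^2+\log d)$. The parameters double, so by Lemma~\ref{l:round} the whole phase takes $O(Lh)$ time. It has $O(\tau^2)$ rounds and therefore performs $O(N\tau^2)$ work.

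After Phase 2, each component has become a single vertex. We give this vertex height $0$ and use its name as the label of the component. During the forward computation we record the arc array and the pointers at every contraction, and the tables and the processor allocation at every shortcut. Phase 3 applies Lemma~\ref{l:undo} to the operations in reverse order. Whenever a contraction is undone, each vertex also copies the label of its root.

Undoing an operation takes asymptotically no more time than was allowed for performing it, and it lengthens the heights by a number of bits that is at most proportional to that time. The heights therefore have $O(\log d+\tau^2)=O(\log n)$ bits and fit into $O(1)$ words. Undoing a whole round, or any contraction outside the rounds, takes $O(N)$ work. Thus Phase 3 stays within the bounds of the earlier phases.

We end with correct labels and a height function of the input graph. Every vertex that has a neighbor of smaller height picks one as its parent. Heights decrease along parent pointers, and each component has exactly one vertex without a parent. So the pointers form a rooted spanning forest.

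At most $O(N)$ processors are active in any step, and $N$ processors simulate them with constant slowdown. The simulation of Section~\ref{sec:prelim} bounds the memory by $O(Nn^{\epsilon/2}\log n)=O(Nn^\epsilon)$.
\end{proof}

\section{Discussion - The Remaining Gap}

A PRAM step can be simulated in $O(1)$ rounds of MPC with strongly sublinear local memory. In that model connectivity needs $\Omega(\log d)$ rounds, unless one cycle can be distinguished from two cycles in $o(\log n)$ rounds~\cite{BDELM,CC}. Under the standard conjecture that this is impossible, our running time is optimal whenever $\log d=\Omega((\log\log n)^2)$, even among randomized algorithms.

For smaller diameters we do not match the additive term $O(\log\log n)$ that~\cite{LTZ} achieves for components with randomization. Our term is the product of $O(\log\log n)$ levels and $O(\log\log n)$ time per level for counting and allocating processors. Chaudhuri~\cite{Chaudhuri} showed that deterministic compression needs $\Omega(\log\log n)$ time with a linear number of processors. This is not a lower bound for connectivity, but it suggests that a faster algorithm would have to share one compression among many levels. We also leave open whether the work and the memory can be made linear.

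\end{document}
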